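\documentclass[10pt,letterpaper]{article}
\usepackage[scale=0.7]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\prism}[1]{#1\mathbin{\square}K_2}
\setlist[enumerate]{label=(\roman*),leftmargin=*,topsep=4pt,itemsep=2pt}

\title{A toughness condition for Hamilton cycles in prisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The prism over a graph $G$ is the Cartesian product $\prism G$, and a $k$-trestle of $G$ is a
$2$-connected spanning subgraph of maximum degree at most $k$. Kaiser, Ryj\'a\v{c}ek, Kr\'al',
Rosenfeld and Voss conjectured that some constant toughness forces a Hamilton cycle in the
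prism. Tk\'a\v{c} and Voss conjectured that, for each $k\ge2$, some constant toughness forces
a $k$-trestle. We prove that every $2^{29}$-tough graph with at least four vertices has a
bipartite $3$-trestle. This establishes the first conjecture, and the second for every $k\ge3$.
The remaining case $k=2$ is Chv\'atal's toughness conjecture.
\end{abstract}

\section{Introduction}

A graph $G$ is $t$-tough if, whenever deleting a vertex set $X$ leaves $g\ge2$ components, we
have $\abs X\ge tg$. Every Hamiltonian graph is $1$-tough. In 1973, Chv\'atal~\cite{Chvatal}
conjectured a partial converse: there is a constant $t$ such that every $t$-tough graph with at
least three vertices has a Hamilton cycle. Bauer, Broersma and Veldman~\cite{BBV} showed that
such a constant is at least $9/4$; the survey~\cite{BBS} describes the history of the problem.
Throughout, graphs are finite and simple, while multigraphs may have parallel edges.

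One approach to the conjecture is to relax the notion of a Hamilton cycle. A $3$-tree is a
spanning tree of maximum degree at most three, and a $2$-walk is a closed spanning walk that
visits each vertex at most twice. The prism $\prism G$ consists of two copies of $G$, with the
two copies of each vertex joined by an edge. For graphs with at least two vertices, these
notions form a hierarchy~\cite{KRKRV}:
$$
\text{Hamilton cycle}\ \Rightarrow\ \text{Hamilton path}\ \Rightarrow\
\text{Hamiltonian prism}\ \Rightarrow\ 2\text{-walk}\ \Rightarrow\ 3\text{-tree}.
$$
Win~\cite{Win} proved that toughness $1$ gives a $3$-tree, and Ellingham and Zha~\cite{EZ}
proved that toughness $4$ gives a $2$-walk. Kaiser, Ryj\'a\v{c}ek, Kr\'al', Rosenfeld and
Voss~\cite{KRKRV} conjectured that the next step can also be taken: there is a constant $t$
such that the prism over every $t$-tough graph is Hamiltonian. They showed that $t$ must be at
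least $9/8$. The conjecture is known for restricted classes, such as $P_4$-free
graphs~\cite{ESS}.

A second relaxation keeps $2$-connectivity and raises the degree. A $k$-trestle is a
$2$-connected spanning subgraph of maximum degree at most $k$, so a $2$-trestle is a Hamilton
cycle. Tk\'a\v{c} and Voss~\cite{TV} conjectured that for every $k\ge2$ there is a constant
$t_k$ such that every $t_k$-tough graph with at least three vertices has a $k$-trestle.

Constant toughness is known to give several related structures. Enomoto, Jackson, Katerinis and
Saito~\cite{EJKS} obtained $2$-factors, which need not be connected.
Hasanvand~\cite{Hasanvand} obtained spanning subgraphs of small maximum degree containing
several edge-disjoint spanning trees, but two such trees already require average degree nearly
four. Recently, Christoph, Hunter and Sudakov~\cite{CHS} showed that an $n$-vertex graph of
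toughness $\omega(\log^3n)$ has a cycle of length $(1-o(1))n$. As far as we know, no constant
toughness has been shown to give either a Hamiltonian prism or a $3$-trestle. We obtain both
from one statement.

\begin{theorem}\label{thm:main}
Every $2^{29}$-tough graph with at least four vertices has a bipartite $3$-trestle.
\end{theorem}

\begin{corollary}\label{cor:conjectures}
Let $G$ be a $2^{29}$-tough graph with at least three vertices. Then $\prism G$ has a Hamilton
cycle, and $G$ has a $k$-trestle for every $k\ge3$.
\end{corollary}

The argument also shows that vertices of degree three become rare as the toughness grows. If
$b\ge32$ is an integer and $G$ is a $2^{19}b^2$-tough graph of order $n\ge4$, then $G$ has a
bipartite $3$-trestle in which the number of vertices of degree three is at most
\begin{equation}\label{eq:precise}
\max\{2,\,7n/b\}.
\end{equation}
Theorem~\ref{thm:main} is the case $b=32$. We have made no attempt to obtain good constants,
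and we do not prove Chv\'atal's conjecture itself.

The main intermediate result provides long even cycles that pass close to every vertex.

\begin{theorem}\label{thm:cycles}
Let $b\ge2$ be an integer, and let $G$ be a noncomplete $2^{14}b^2$-tough graph. Then $G$ has
a family of vertex-disjoint even cycles, each of length at least $b$, and a partition of $V(G)$
into sets of size at most $2^{14}b^2$, such that each set induces a connected subgraph and meets
a cycle of the family.
\end{theorem}

Our method shares its broad outline with the linking lemma of Ai and Shi~\cite[Section~4]{AS}, which they used to
prove a Chv\'atal--Erd\H{o}s condition for digraphs. They divide the vertices into parts and
choose disjoint connections forming a tree on the parts. They then complete this tree to a
connected balanced quotient with few terminals in each part, and lift the quotient back to the
original digraph. The connectivity required depends on the number of parts and not on the
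order. Their tree is grown greedily: the vertices used so far are deleted, and the connectivity
supplies one more connection.

In a tough graph the number of parts is unbounded, so we cannot afford to delete all the used
vertices. We instead delete a number of vertices proportional to the number of tree edges still
missing. This is also proportional to the number of components to be joined, which is the
quantity that toughness controls. The exchange lemma that permits this accounting is not new.
It follows from topological results of Aharoni and Berger~\cite{AB} and
Meshulam~\cite{Meshulam}, and we prove it by the alternating-tree method of
Haxell~\cite{Haxell}. We do not need the sampling theorem of~\cite{AS}.

Three further ingredients have earlier sources. The passage to a bipartite subgraph uses the
maximum-cut argument for edge-connectivity in~\cite{Thomassen}. Li and Ning~\cite{LN} use a
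maximal packing of even cycles to make the remainder sparse. The step from bipartite trestles
to prisms goes back to Paulraja~\cite{Paulraja} and to \v{C}ada, Kaiser, Rosenfeld and
Ryj\'a\v{c}ek~\cite{CKRR}.

Section~2 collects elementary estimates and the reduction to prisms. Section~3 contains the
exchange lemma, and Section~4 our linking lemma. In Section~5 we apply the linking lemma twice:
to paths, which gives Theorem~\ref{thm:cycles}, and then to the resulting cycles, which gives
Theorem~\ref{thm:main}.

\section{Preliminaries}

For $U\subseteq V(G)$, let $N(U)$ be the set of vertices having a neighbour in $U$; we allow
$N(U)$ to intersect $U$. A noncomplete $t$-tough graph is $2t$-connected, and so has minimum
degree at least $2t$. A multigraph is $\ell$-edge-connected if every partition of its vertices
into two nonempty sets is crossed by at least $\ell$ edges. A single vertex satisfies this
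condition vacuously.

Besides Hall's theorem, we use two classical results. Petersen's theorem~\cite{Petersen} states
that every $2$-edge-connected cubic multigraph has a $2$-factor. Jaeger's
theorem~\cite{Jaeger} states that every $4$-edge-connected multigraph has a connected spanning
subgraph in which all degrees are even.

\begin{lemma}\label{lem:sparse}
Let $G$ be a noncomplete $t$-tough graph, and let $U\subseteq V(G)$.
\begin{enumerate}
\item If $\chi(G[U])\le q$, then $\abs{N(U)}\ge t\abs U/q$.
\item If $G[U]$ has no path with $m$ vertices, then $\chi(G[U])\le m$.
\item If $b\ge4$ and $G[U]$ has no even cycle of length at least $b$, then $\chi(G[U])\le b$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), we may assume $U\ne\varnothing$. Take an independent set $I\subseteq U$ with
$\abs I\ge\abs U/q$. If $\abs I\ge2$, the vertices of $I$ are isolated in $G-N(I)$, so
$\abs{N(I)}\ge t\abs I$. If $\abs I=1$, the same inequality follows from the minimum degree.

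A graph of minimum degree at least $m$ has a path with $m$ vertices. A graph of minimum degree
at least $b$ has a spanning bipartite subgraph of minimum degree at least $b/2$, given by a
maximum cut. In that subgraph, an end of a longest path and its furthest neighbour on the path
close an even cycle of length at least $b$. Thus, in (ii) and (iii), every nonempty subgraph of
$G[U]$ has a vertex of degree less than $m$ or $b$, respectively. Greedy colouring gives both
bounds.
\end{proof}

We include the short proof of the following known fact; see~\cite{CKRR,Paulraja}.

\begin{lemma}\label{lem:prism}
If $H$ is bipartite, $2$-connected and of maximum degree at most three, then $\prism H$ has a
Hamilton cycle.
\end{lemma}

\begin{proof}
Call the edge between the two copies of $v$ the rung at $v$. The prism over an even cycle has a
Hamilton cycle using every rung: take the edges of the cycle alternately in the two copies. We
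may therefore assume that $H$ is not a cycle.

Suppressing the vertices of degree two gives a $2$-edge-connected cubic multigraph. By
Petersen's theorem, $H$ has disjoint cycles $C_1,\ldots,C_r$ covering its vertices of degree
three. The other edges form vertex-disjoint paths whose ends lie on these cycles and whose
interiors cover all remaining vertices. Since $H$ is connected, some of these paths form a
spanning tree when the cycles are contracted.

Every $C_i$ is even. Start with a Hamilton cycle using every rung in each $\prism{C_i}$. For
each path of the tree, delete the rungs at its ends and insert both copies of the path. This
merges two cycles at each step and ends with one cycle. For every other path
$vu_1\cdots u_jw$ with $j\ge1$, replace the rung at $v$ by both copies of $vu_1\cdots u_j$
and the rung at $u_j$. No rung is removed twice, because the paths are disjoint. The resulting
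cycle covers $\prism H$.
\end{proof}

\section{Bases without conflicts}

Suppose that some pairs of distinct elements of a matroid are declared to conflict. A set is
conflict-free if it contains no such pair. In this section, independence always refers to the
matroid, and we abbreviate $F\cup\{e\}$ to $F+e$.

\begin{lemma}\label{lem:exchange}
Let $M$ be a matroid of rank $r$ on a finite set $E$. Suppose that, for every independent set
$F$ with $\abs F<r$ and every $Y\subseteq E$ with $\abs Y\le2(r-\abs F)$, there is an element
$e\notin F\cup Y$ such that $F+e$ is independent and $e$ conflicts with no element of $Y$. Then
$M$ has a conflict-free basis.
\end{lemma}

\begin{proof}
Suppose not. Let $B$ be a largest conflict-free independent set, so $\abs B<r$. Given distinct
elements $e_1,\ldots,e_j$ outside $B$, let $Y_i$ be the set of elements of $B$ conflicting with
$e_i$, and put $B_i=B\setminus(Y_1\cup\cdots\cup Y_{i-1})$. Call the sequence a chain for $B$ if
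\begin{enumerate}[label=(\alph*)]
\item $B_i+e_i$ is independent for every $i\le j$;
\item for every $i\le j$, the element $e_i$ conflicts with nothing in
$\{e_1,\ldots,e_{i-1}\}\cup Y_1\cup\cdots\cup Y_{i-1}$;
\item $Y_i\ne\varnothing$ for every $i<j$.
\end{enumerate}
The empty sequence is a chain, and (b) makes the sets $Y_i$ disjoint. Among all choices of $B$
and of a chain for $B$, take one whose signature $(\abs{Y_1},\ldots,\abs{Y_j},\infty)$ is
lexicographically least.

Suppose first that $j=0$ or $Y_j\ne\varnothing$. Put $F=B_{j+1}$ and
$Y=\{e_1,\ldots,e_j\}\cup(B\setminus F)$. Then
$$
\abs Y\le2\abs{B\setminus F}\le2(r-\abs F).
$$
The element supplied by the hypothesis extends the chain and lowers its signature, a
contradiction.

Hence $j\ge1$ and $Y_j=\varnothing$, so $B+e_j$ is conflict-free. By the maximality of $B$, it
contains a circuit $Z$. By (a), this circuit meets $Y_1\cup\cdots\cup Y_{j-1}$. Choose the least
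$i$ for which $Z\cap Y_i\ne\varnothing$, and take $y\in Z\cap Y_i$. Then $B'=B-y+e_j$ is a
conflict-free independent set of the same size as $B$.

By (b), $e_j$ conflicts with none of $e_1,\ldots,e_i$. The sets of elements of $B'$ conflicting
with these elements are therefore $Y_1,\ldots,Y_{i-1},Y_i-y$. For each $l\le i$, the choice of
$i$ gives $Z\subseteq B_l+e_j$. Thus $B_l-y+e_j$ has the same span as $B_l$, and (a) is
preserved. It follows that $e_1,\ldots,e_i$ is a chain for $B'$ with a smaller signature. This
contradiction proves the lemma.
\end{proof}

\section{Linking paths and even cycles}

Let $H_1,\ldots,H_p$ be vertex-disjoint subgraphs of $G$, called parts, and let $R$ be the union
of their vertex sets. A link is a path with its ends in two different parts and its interior
outside $R$. The quotient of a family of links is the multigraph on $\{1,\ldots,p\}$ with one
edge $ij$ for each link between $H_i$ and $H_j$.

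A cell partition is a partition of $V(G)$ into sets, called cells, each of which induces a
connected subgraph and contains exactly one vertex of $R$. We write $\rho(x)$ for the vertex of
$R$ in the cell of $x$, and call it the root of that cell.

The next lemma links the parts and, at the same time, reserves four private neighbours for
every vertex of a sparse set $L$.

\begin{lemma}\label{lem:linking}
Let $\ell,h,c,q,p$ be positive integers, and put $s=16\ell(2h-1)$. Let $G$ be a noncomplete
$t$-tough graph with
\begin{equation}\label{eq:hypothesis}
t\ge\max\{sc,\,36\ell q\}.
\end{equation}
Suppose that each of the parts $H_1,\ldots,H_p$ is a path or an even cycle with at least $s$
vertices, and that there is a cell partition with cells of size at most $c$. Let
$L\subseteq V(G)\setminus R$ satisfy $\chi(G[L])\le q$.

Then there are a family $\mathcal Q$ of at most $(2\ell-1)(p-1)$ vertex-disjoint links and
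pairwise disjoint four-element sets $S(u)\subseteq N(u)$, for $u\in L$, such that
\begin{enumerate}
\item the union of the parts and the links of $\mathcal Q$ is bipartite;
\item the quotient of $\mathcal Q$ is $\ell$-edge-connected;
\item two ends of links of $\mathcal Q$ in the same part are at distance at least $h$ in that
part;
\item no set $S(u)$ contains an end of a link of $\mathcal Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\le j\le2\ell-1$, let $E_j$ be a separate copy of the set of edges $xy$ of $G$ for which
$\rho(x)$ and $\rho(y)$ lie in different parts. Regard each such edge as joining the indices of
those parts, and give $E_j$ the resulting graphic matroid. Its rank is $p-1$, since $G$ is
connected.

Let $E_0$ be the set of pairs $(u,v)$ with $u\in L$ and $v\in N(u)$. A subset of $E_0$ is
independent if it has at most four pairs with any given first coordinate. This matroid has rank
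$4\abs L$, by the minimum degree of $G$. Let $M$ be the direct sum of the $2\ell$ matroids on
$E_0,\ldots,E_{2\ell-1}$.

The footprint of an edge $xy$ is $\{\rho(x),\rho(y)\}$, and the footprint of a pair $(u,v)$ is
$\{v\}$. Two roots are close if they lie in the same part at distance less than $h$ in that
part. Thus a root is close to at most $2h-1$ roots, itself included. Two distinct elements of
$M$ conflict if their footprints intersect, or if both are edges and a root in one footprint is
close to a root in the other.

The three claims below choose a basis of $M$, turn its edges into links, and discard the links
of the wrong parity.

\begin{claim}\label{cl:basis}
The matroid $M$ has a conflict-free basis.
\end{claim}

\begin{proof}[Proof of the claim]
We verify the hypothesis of Lemma~\ref{lem:exchange}. Given $F$ and $Y$ as in that lemma, let
$\delta_j$ be the rank of $E_j$ minus $\abs{F\cap E_j}$. Fix $j$ with $\delta_j$ largest. Then
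\begin{equation}\label{eq:deficiency}
\delta_j\ge1,\qquad \abs Y\le4\ell\delta_j.
\end{equation}

Suppose first that $j\ge1$. The forest $F\cap E_j$ has $g=\delta_j+1\ge2$ components on the
part indices. Assigning every cell to the component of the part containing its root divides
$V(G)$ into $g$ classes, each containing at least $s$ cells. Call a cell blocked if its root is
close to a root in the footprint of an element of $Y$. By~\eqref{eq:deficiency}, the number of
blocked cells is at most
$$
2(2h-1)\abs Y\le8\ell(2h-1)(g-1)=s(g-1)/2.
$$
Let $X$ be their union. At most $(g-1)/2$ classes are contained in $X$. Hence at least $(g+1)/2$
classes, and in particular at least two, meet $G-X$. On the other hand,
\eqref{eq:hypothesis} gives
$$
\abs X\le sc(g-1)/2<t(g+1)/2.
$$
By toughness, some edge of $G-X$ joins different classes. Its copy in $E_j$ extends the forest.
Since its two cells are not blocked, this copy is not in $Y$ and conflicts with no element of
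$Y$.

Now suppose that $j=0$. Let $U$ be the set of vertices of $L$ that are the first coordinate of
fewer than four pairs in $F$. Then $U\ne\varnothing$ and $\delta_0\le4\abs U$. Exclude all
vertices in the footprints of elements of $Y$, and all second coordinates of pairs in $F$ whose
first coordinate lies in $U$. By~\eqref{eq:deficiency}, \eqref{eq:hypothesis} and
Lemma~\ref{lem:sparse}(i), the number of excluded vertices is at most
$$
2\abs Y+3\abs U\le(32\ell+3)\abs U<t\abs U/q\le\abs{N(U)}.
$$
Some $u\in U$ therefore has a neighbour $v$ that is not excluded. The pair $(u,v)$ lies outside
$F\cup Y$, extends $F$, and conflicts with no element of $Y$.
\end{proof}

Fix such a basis. For $u\in L$, let $S(u)$ consist of the second coordinates of its four pairs
with first coordinate $u$. These sets are disjoint, since the footprints in the basis are
disjoint.

\begin{claim}\label{cl:links}
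There is a family $\mathcal Q_0$ of $(2\ell-1)(p-1)$ vertex-disjoint links that satisfies
\textup{(iii)} and \textup{(iv)} and has a $(2\ell-1)$-edge-connected quotient.
\end{claim}

\begin{proof}[Proof of the claim]
Extend each edge $xy$ of the basis by a path from $x$ to $\rho(x)$ inside the cell of $x$, and
by a path from $y$ to $\rho(y)$ inside the cell of $y$. A cell has only one vertex of $R$, so
the result is a link whose ends form the footprint of $xy$. Different edges of the basis use
different cells, so these links are disjoint. Properties (iii) and (iv) follow from the
definition of a conflict. The quotient is the union of $2\ell-1$ edge-disjoint spanning trees.
\end{proof}

\begin{claim}\label{cl:parity}
Some subfamily $\mathcal Q\subseteq\mathcal Q_0$ satisfies \textup{(i)} and \textup{(ii)}.
\end{claim}

\begin{proof}[Proof of the claim]
Properly colour each part with two colours. Call a link consistent if the colours of its ends
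extend to a proper $2$-colouring of the link. Choose the colourings of the parts to maximize the
number of consistent links in $\mathcal Q_0$, and let $\mathcal Q$ consist of those links. They
are disjoint, so (i) holds.

Let $A$ be a nonempty proper subset of $\{1,\ldots,p\}$. Interchanging the colours in all parts
indexed by $A$ changes the consistency of exactly those links that have one end in these parts
and one end outside them. By maximality, at least half of these links are consistent. There are
at least $2\ell-1$ of them, so at least $\ell$ belong to $\mathcal Q$. This proves (ii).
\end{proof}

Properties (iii) and (iv) pass from $\mathcal Q_0$ to $\mathcal Q$, which completes the proof.
\end{proof}

\section{Proof of the toughness bound}

A maximal family of long cycles could leave vertices arbitrarily far from all of its members,
and would then admit no partition into small cells. For paths this difficulty does not arise.
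We therefore start with paths, and obtain the cycles by lifting an even subgraph of their
quotient.

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
Put $m=128b$, so that $G$ is $m^2$-tough. Take a maximal family $P_1,\ldots,P_p$ of disjoint
paths with exactly $m$ vertices, and let $W$ be the set of uncovered vertices. By
Lemma~\ref{lem:sparse}(i) and (ii), every $U\subseteq W$ satisfies
$\abs{N(U)}\ge m\abs U\ge2\abs U$. Hall's theorem gives pairwise disjoint two-element sets
$T(w)\subseteq N(w)$ for $w\in W$.

Draw an arc from each $w\in W$ to both vertices of $T(w)$. From every $w\in W$, some directed
path leaves $W$. Otherwise the set $Z$ of vertices reachable from $w$ would contain all the
disjoint sets $T(z)$ with $z\in Z$, giving $2\abs Z\le\abs Z$. For each $w\in W$, retain one arc
that begins a shortest directed path from $w$ to $V(G)\setminus W$.

At most one arc enters each vertex. The retained arcs therefore form disjoint paths covering
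$W$, each ending at its only vertex outside $W$. Such a path has at most $m$ vertices, since
$G[W]$ has no path with $m$ vertices. Together with the remaining vertices as singletons, these
paths give a cell partition for the parts $P_1,\ldots,P_p$, with cells of size at most $m$.

Let $A_i$ be the union of the cells rooted on $P_i$. The sets $A_i$ partition $V(G)$, induce
connected subgraphs, and have size at most $m^2$. Since $G$ has minimum degree at least $2m^2$,
we have $p\ge2$.

Apply Lemma~\ref{lem:linking} with
$$
\ell=4,\qquad h=b,\qquad c=m,\qquad q=1,\qquad L=\varnothing.
$$
Here $s=64(2b-1)<m$, so its hypotheses hold. The resulting quotient is $4$-edge-connected. By
Jaeger's theorem, we can keep a subfamily of the links whose quotient is connected and has all
degrees even. Each $P_i$ then contains a positive even number of ends of these links, say
$z_1,\ldots,z_{2j}$ in order along $P_i$. Keep the subpaths of $P_i$ from $z_1$ to $z_2$, from
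$z_3$ to $z_4$, and so on.

The kept links and subpaths form a $2$-regular graph, which is bipartite by
Lemma~\ref{lem:linking}(i). Each of its cycles contains a kept subpath, and so has length at
least $b$ by Lemma~\ref{lem:linking}(iii). Every $A_i$ contains a kept subpath. These cycles and
the sets $A_i$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We establish the stronger statement accompanying~\eqref{eq:precise}. Let $b\ge32$ and
$t=2^{19}b^2$, and let $G$ be a $t$-tough graph of order $n\ge4$. Suppose first that $G$ is
complete. If $n$ is even, take a Hamilton cycle. If $n$ is odd, take a cycle of length $n-1$ and
join the remaining vertex to two vertices at distance two on it. We may now assume that $G$ is
not complete.

Take the cycles and the partition given by Theorem~\ref{thm:cycles}. Extend the cycles to a
maximal family $C_1,\ldots,C_p$ of disjoint even cycles of length at least $b$. Let $R$ be their
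vertex set, and put $L=V(G)\setminus R$. Lemma~\ref{lem:sparse}(iii) and (i) give
\begin{equation}\label{eq:remainder}
\chi(G[L])\le b,\qquad \abs L\le bn/t.
\end{equation}
Each set of the partition induces a connected subgraph meeting $R$. This subgraph has a
spanning forest with exactly one vertex of $R$ in each tree. These trees give a cell partition
for the parts $C_1,\ldots,C_p$, with cells of size at most $2^{14}b^2$.

Apply Lemma~\ref{lem:linking} with
$$
\ell=2,\qquad h=1,\qquad c=2^{14}b^2,\qquad q=b.
$$
Its hypotheses hold because $s=32\le b$, $sc=t$ and $72b\le t$. We obtain at most $3(p-1)$
links and the sets $S(u)$ for $u\in L$.

Let $G_0$ be the union of the cycles and the links. It is bipartite and has maximum degree at
most three. Since the quotient is $2$-edge-connected, $G_0$ is connected and has no bridge. A
cutvertex of degree at most three is incident with a bridge, so $G_0$ is $2$-connected. Fix a
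proper $2$-colouring of $G_0$.

We add the remaining vertices one at a time. Let $Z\subseteq L$ be the set of vertices not yet
added, and suppose that it is nonempty. Since the sets $S(u)$ are disjoint,
$$
\sum_{u\in Z}\abs{S(u)\cap Z}\le\abs Z.
$$
For some $u\in Z$, at least three vertices of $S(u)$ therefore belong to the current graph. Two
of them have the same colour. Add $u$, join it to these two vertices, and give it the other
colour. The graph remains bipartite and $2$-connected. Continuing in this way produces a
spanning subgraph $H$ of $G$.

It remains to check the degrees. Every vertex starts with two edges: those of its cycle, those
of the link in whose interior it lies, or those with which it was added. A vertex receives a
further edge only as an end of a link or as a member of a set $S(u)$. The links are disjoint,
the sets $S(u)$ are disjoint, and by Lemma~\ref{lem:linking}(iv) no vertex has both roles. Thus
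$H$ is a bipartite $3$-trestle.

Each link and each added vertex accounts for two vertices of degree three. Since $p\le n/b$,
\eqref{eq:remainder} bounds their total number by
$$
6(p-1)+2\abs L\le\frac{6n}{b}+\frac{2bn}{t}\le\frac{7n}{b}.
$$
This proves~\eqref{eq:precise}, and $b=32$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conjectures}]
If $G$ has three vertices, it is a triangle and both assertions are immediate. Otherwise
Theorem~\ref{thm:main} gives a bipartite $3$-trestle $H$. It is a $k$-trestle for every
$k\ge3$, and $\prism H$ is a spanning subgraph of $\prism G$ with a Hamilton cycle by
Lemma~\ref{lem:prism}.
\end{proof}

The vertices of degree three arise because a cycle used as a part keeps all its edges when
links are attached. Removing them in the manner of~\cite{AS} would require parts that can be
covered by disjoint paths with prescribed ends. A cycle does not have this property, and we do
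not know whether constant toughness supplies parts that do. The argument therefore leaves the
case $k=2$ open.

\end{document}
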